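# The typical size of real character sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\sum_{n\le x}\chi_d(n)=o(\sqrt x)$ for almost all fundamental discriminants $|d|\asymp D$, whenever $x\to\infty$ and $x=o(D)$. For $x\le D^{1/4-\delta}$ we also prove matching lower bounds. The typical size is then $\sqrt x(\log\log x)^{-1/4}$, while the mean absolute value has order $\sqrt x(\log\log x)^{3/4}$.

## 1. Introduction

Let $D$ be large. Write $\mathbb P_D,\mathbb E_D$ for the uniform probability and average over fundamental discriminants with $D<|d|\le2D$. For $1\le x\le D$ put
$$S_d(x)=\sum_{n\le x}\chi_d(n),\qquad y=\min(x,D/x),\qquad T=\log\log(100y).$$

**Previous results.** Harper [H1] proved that sums of Steinhaus and Rademacher random multiplicative functions have typical size $\sqrt x/(\log\log x)^{1/4}$. In [H2] he transferred the upper bound to the family of all characters modulo a prime. I recall that a 2026 preprint of his gives matching lower bounds for that family. Hamdan, Leung and Wong [HLW] proved the upper bound for Hecke eigenvalues in the level aspect, and report a weight-aspect result of Xu and Zheng.

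For real characters, the best general bound I know is Armon's $\mathbb E_DS_d(x)^2\ll x\log D$ [A], which sharpens one of Jutila. Work of Gao–Zhao and Munsch–Toma concerns higher moments. I know of no earlier bound $o(\sqrt x)$ for typical $d$ when $x$ is a power of $D$. This account is from memory, without a literature search.

The difficulty comes from squares. When $x$ is a small power of $D$, they give $S_d(x)$ mean $\asymp\sqrt x$ and mean square $\asymp x\log x$. Thus the literal analogue of Harper's first-moment bound is false.

**New results.** Fix $0<q<1/2$ and $0<\delta<1/10$. Implied constants may depend on them. Both theorems are unconditional.

**Theorem 1.** *Uniformly for $1\le x\le D$ and $1\le\lambda\le(\log100y)^{1/2-\delta}$,*
$$\mathbb P_D\Big(|S_d(x)|>\lambda\frac{\sqrt x}{T^{1/4}}\Big)\ll\frac1\lambda,\qquad 
\mathbb E_D|S_d(x)|^{2q}\ll\Big(\frac x{\sqrt T}\Big)^q,\qquad 
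\mathbb E_D|S_d(x)|\ll\sqrt x\,T^{3/4}.$$
*In particular, $S_d(x)=o(\sqrt x)$ for almost all $d$ if $x\to\infty$ and $x=o(D)$.*

**Theorem 2.** *If $x_0(\delta)\le x\le D^{1/4-\delta}$, all three estimates hold with $\asymp$ in place of $\ll$.*

I do not prove lower bounds for larger $x$.

**Method.** The idea taken from [HLW] is that a multiplicative chaos bound can be transferred to a family with only approximate orthogonality, using short polynomials. Ours are controlled by norms of the same form as the *Hecke norms* of [HLW],
$$\|c\|_{(m)}^2=\sum_n\binom{m+\omega(n)}m|c(n)|^2.$$
For real characters we must condition on far more primes than in [H2, HLW]. Our norms are Sobolev norms, and we bound them for a function of the whole chaos integral. This allows conditioning on all primes up to $y^{1/T^{O(1)}}$. Poisson summation replaces Petersson's formula and produces an off-diagonal main term, which the same chaos integral controls.

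## 2. The random Euler product

Let $\varepsilon_p$, for odd primes $p$, be independent uniform signs. Unadorned $\mathbb E,\mathbb P,\|\cdot\|_s$ refer to the random model. Put
$$F_P(z)=\prod_{2<p\le P}(1-\varepsilon_pp^{-1/2-z})^{-1}.$$
Suppose $P\ge3$, $|\sigma|\le1/10$ and $\sigma\ge-1/\log P$. Set $N=\log\min(\log P,1/|\sigma|)$ and $\rho(t)=\min(N,\log^+(1/|t|))$. The prime number theorem gives the standard estimate
$$\sum_{2<p\le P}\frac{\cos(t\log p)}{p^{1+2\sigma}}=\rho(t)+O(\log\log(10+|t|)).\tag{2.1}$$

**Proposition 3.** *Let $N$ be large, let $1_{[0,1]}(t)\ll\mu(t)\ll(1+|t|)^{-3/2}$, and put $K=e^{-N}\int_{\mathbb R}|F_P(\sigma+it)|^2\mu(t)\,dt$.*

1. *$\mathbb EK^q\ll N^{-q/2}$ and $\mathbb EK^{1/2}\ll N^{3/4}$.*
2. *For $0<\lambda\le e^{(1/2-\delta)N}$ we have $\mathbb E\min(1,K\sqrt N/\lambda^2)\ll1/\lambda$. If also $\lambda\ge1$, then $\mathbb P(K\sqrt N>c\lambda^2)\gg1/\lambda$ for a constant $c>0$.*
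3. *Let $K'=e^{-2N}\int|F_P(\sigma+it)|^2d\nu(t)$, where $\nu$ is a measure on $[-e^{-N},e^{-N}]$ of mass $|\nu|$. Then $\mathbb EK'^{1/2}\ll|\nu|^{1/2}$. If $|\nu|\le N^{O(1)}$, the first bounds in parts 1 and 2 hold for $K'$.*

The dissection below follows [HLW], and the appeal to Gaussian chaos follows Gorodetsky and Wong's short proof of Helson's conjecture. The proposition may overlap with work of Leung on random models announced in [HLW].

*Proof.* Put $X(t)=\sum_{2<p\le P}\varepsilon_pp^{-1/2-\sigma}\cos(t\log p)$. Up to errors as in (2.1), we have $\log|F_P(\sigma+it)|^2=2X(t)+\rho(t)$, and $X$ has covariance $\frac12\rho(t-t')+\frac12\rho(t+t')$.

**Gaussian comparison.** Let $\nu$ be a finite measure on a compact set. Let $G$ be a continuous centred Gaussian field there, with covariance within $C\ge1$ of that of $X$. We claim
$$\mathbb E\min\Big(1,\int e^{2X}d\nu\Big)=e^{O(C)}\,\mathbb E\min\Big(1,\int e^{2G}d\nu\Big).\tag{2.2}$$
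We may replace $\min(1,v)$ by $\varphi(v)=v/(1+v)$. As a function $g(s)$ of a single coordinate $\varepsilon_p=s$, the quantity $\varphi(\int e^{2X}d\nu)$ satisfies
$$g(s)=e^{O(|s|/\sqrt p)}g(0),\qquad g'''(s)\ll p^{-3/2}g(s).$$
By Taylor's theorem, replacing $\varepsilon_p$ by a standard Gaussian changes the expectation by a factor $e^{O(p^{-3/2})}$. So we may assume that $X$ is Gaussian.

Kahane's inequality says that increasing the covariance pointwise decreases $\mathbb E\varphi(\int e^{2G-2\mathbb EG^2}d\nu)$, since $\varphi$ is concave. Apply it after adding an independent Gaussian of variance $C$ to either field, and use $\varphi(uv)\ge\min(1,u)\varphi(v)$. This proves (2.2). Scaling $\nu$ and integrating gives the same comparison for moments of order in $(0,1)$.

**Gaussian input.** Fix a smooth, nonnegative, compactly supported positive-definite function $k$ with $k(0)=1$. Let $\Xi_n$ be the stationary centred Gaussian field with covariance
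$$\int_1^{e^n}k(uv)\,dv/v=\min(n,\log^+(1/|u|))+O(1).$$
For a fixed interval $I$ put $Z(n)=\int_Ie^{\sqrt2\,\Xi_n(u)-n}du$. By [DRSV], $\sqrt nZ(n)$ converges in law to an almost surely positive variable, and $\mathbb EZ(n)^a\ll_a(n+1)^{-a/2}$ for $0<a<1$.

Let $\mathcal B$ be an independent Brownian motion and $M_r=e^{\mathcal B_r-r/2}$, so that $\mathbb EM_r^{2a}=e^{-a(1-2a)r}$. We apply (2.2) in three regions.

* On $I_r=[e^{-r-1},e^{-r}]$, for integers $0\le r\le N$, take $G(t)=\mathcal B_r+\Xi_{N-r}(e^rt)/\sqrt2$. This compares $e^{-N}\int_{I_r}|F_P|^2$ with $M_r^2Z_r$, where $Z_r$ has the law of $Z(N-r)$. With independent fields $\Xi$, the comparison also holds on the union of the $I_r$ with $r$ even.
* On $[-e^{-N},e^{-N}]$ take $G=\mathcal B_N$. This compares $K'$ with $|\nu|M_N^2$.
* On $[n,n+1]$, $n\ge1$, take $G=\Xi_N/\sqrt2$, losing a factor $\log^{O(1)}(10+n)$. Summing over $n$, the part of $K$ with $|t|\ge1$ has $\frac34$-moment $O(N^{-3/8})$. This is acceptable in all the upper bounds.

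The moment bounds now follow from symmetry and subadditivity, since $\sum_re^{-q(1-2q)r}(N-r+1)^{-q/2}\ll N^{-q/2}$ and $\sum_r(N-r+1)^{-1/4}\ll N^{3/4}$.

**Upper tail.** Tilting the measure by $M_r$ turns $\log M_r$ into $\mathcal B_r+r/2$. The terms $r\le(1-\delta)N$ therefore contribute
$$\ll\sum_r\mathbb E\min\big(1,(M_r/\lambda)^{3/2}\big)\le\frac1\lambda\sum_r\mathbb Ee^{-|\mathcal B_r+r/2-\log\lambda|/2}\ll\frac1\lambda.$$
The last step holds because a Gaussian walk with drift spends bounded expected time in each unit interval. For the remaining $r$, and for $K'$, use $\min(1,v)\le v^a$ with $2a=1-\delta/2$. They contribute $\ll\lambda^{-1}N^{O(1)}e^{-\delta^2N/8}$.

**Lower tail.** By the same tilt, the continuous process $M$ hits $\lambda$ by time $(1-\delta)N-2$ with probability at least $1/(2\lambda)$. By the strong Markov property, $M_r\ge\lambda$ for some even $r\le(1-\delta)N$ with probability $\gg1/\lambda$. At the first such $r$, we have $Z_r\gg N^{-1/2}$ with conditional probability $\gg1$.

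Thus $v=K\sqrt N/\lambda^2$ satisfies $\mathbb E\min(1,v)\gg1/\lambda$. The upper bound gives $\mathbb E\min(1,v)\le\mathbb P(v>c)+O(\sqrt c/\lambda)$. Take $c$ small. ∎

## 3. Approximation by short polynomials

A *polynomial* is a finite sum $A=\sum\hat A(\ell)\varepsilon_\ell$ over odd squarefree $\ell$, where $\varepsilon_\ell=\prod_{p\mid\ell}\varepsilon_p$. Its *length* is the largest $\ell$ that occurs, and its *degree* is the largest $\omega(\ell)$.

Let $\partial_p$ be the derivative of this multilinear expression in $\varepsilon_p$, and $\partial_I=\prod_{p\in I}\partial_p$. The noise operator $H_t\varepsilon_\ell=e^{-t\omega(\ell)}\varepsilon_\ell$ is a contraction on every $L^s$.

**Lemma 4.** *Fix $s\ge2$. Let $\mathcal X$ be a finite-dimensional subspace of a space $L^s(\ell^2)$, and let $g:\{\pm1\}^n\to\mathcal X$. For $0<t\le1$ and $m\ge1$, some $\mathcal X$-valued polynomial $A$ of degree $\ll_smt^{-O_s(1)}$ satisfies $\|H_tg-A\|_s\le e^{-m}\|g\|_s$.*

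*Proof.* Mendel and Naor [MN, Theorem 5.1] prove the following. If $1<s'<\infty$, and $\phi$ takes values in a $K$-convex Banach space and has no terms of degree below $k$, then
$$\|H_t\phi\|_{s'}\le Ce^{-ck\min(t,t^C)}\|\phi\|_{s'}.$$
The constants depend only on $s'$ and a bound for the $K$-convexity constant. For our spaces $\mathcal X$, and hence their duals, that constant is $O_s(1)$.

Let $s'$ be conjugate to $s$. By Hahn–Banach, the distance from $H_tg$ to the polynomials of degree below $k$ is $\sup\mathbb E\langle g,H_t\phi\rangle$, taken over such $\mathcal X^*$-valued $\phi$ of norm one. ∎

**Lemma 5.** *Let $P$ be large and $V=\int|F_P(z)|^2d\nu(z)$, where $\nu$ is any finite positive measure on $|\Re z|\le1/\log P$. Put $a=1/(1+V)$. For fixed $s\ge2$ and every integer $m\ge2$, some real polynomial $A$ in the primes up to $P$ satisfies*
$$\deg A\le(m\log\log P)^{O_s(1)},\qquad\|a-A\|_s\le e^{-m}.$$

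*Proof.* Since $\varepsilon_p=\pm1$, we can write $V=\int\exp(\sum\varepsilon_p\alpha_p(z))\,d\nu'(z)$, with $\nu'$ positive, $\alpha_p$ real and $|\alpha_p|\le c_0/\sqrt p$. This extends $V$ to complex $\varepsilon_p$. If $\sum c_0|\Im\varepsilon_p|/\sqrt p\le1$, then $\Re V\ge0$, so $|a|\le1$.

A discrete derivative is an average of the corresponding ordinary derivative. Cauchy's estimate therefore gives
$$|\partial_Ia|\le|I|^{|I|}\prod_{p\in I}c_0/\sqrt p.$$
Put $\Sigma=c_0^2\sum_{p\le P}1/p$. By the identities of Vandermonde and Parseval, the Hecke norm satisfies
$$\|\hat a\|_{(m)}^2=\sum_{j\le m}\binom mj\sum_{|I|=j}\|\partial_Ia\|_2^2\le(1+em\Sigma)^m.$$
Since $(1-e^{-t\omega})^{2m}\le(t\omega)^m\le(tm)^m\binom{m+\omega}m$, we obtain
$$\|(1-H_t)^ma\|_2^2\le\big(tm(1+em\Sigma)\big)^m.$$
Also $\|(1-H_t)^ma\|_\infty\le2^m$. Take $t=c_s/(m^2\Sigma)$ with $c_s$ small. Interpolation gives $\|(1-H_t)^ma\|_s\le e^{-m}/2$.

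Finally, $a-(1-H_t)^ma=H_tg$, where $g=\sum_{j<m}(1-H_t)^ja$ is bounded by $2^m$. Apply Lemma 4 with $3m$ in place of $m$. ∎

**Lemma 6.** *Let $\mathbf g$ be a Euclidean-valued function of $(\varepsilon_p)_{p\le Y}$ with $\|\mathbf g\|_4\le1$ and $\|\partial_p\mathbf g\|_4\le p^{-1/2}$. For $0<\beta<1$, some polynomial $\mathbf B$ in these variables has length at most $Y^{O_\beta(1)}$ and satisfies $\|\mathbf g-\mathbf B\|_4\le\beta$.*

*Proof.* For $j\ge1$, let $H_t^{(j)}$ be the noise operator on the block $Y^{2^{-j}}<p\le Y^{2^{1-j}}$. It averages out a random subset $I$ of the block, containing each prime with probability $1-e^{-t}$. For fixed $I$, Burkholder's martingale inequality gives
$$\|\mathbf g-\mathbb E_I\mathbf g\|_4^2\ll\sum_{p\in I}\|\partial_p\mathbf g\|_4^2.$$
Hence $\|\mathbf g-H_t^{(j)}\mathbf g\|_4\ll\sqrt t$. Choose $t_j\asymp\beta_j^2$ to make this at most $\beta_j=\beta/(10j^2)$.

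Start with $\mathbf B_0=\mathbf g$. Lemma 4 gives $\mathbf B_j$, of degree $\beta_j^{-O(1)}$ in block $j$, with
$$\|\mathbf B_j-H_{t_j}^{(j)}\mathbf B_{j-1}\|_4\le\beta_j\|\mathbf B_{j-1}\|_4.$$
Here $\mathcal X$ is the space of functions of the other blocks obeying the degree bounds already imposed, so those bounds persist. Inductively, $\|\mathbf B_j-\mathbf g\|_4\le3\sum_{i\le j}\beta_i\le\beta$. The final length is at most $Y$ to the power $\sum_j2^{1-j}\beta_j^{-O(1)}$. ∎

## 4. A twisted second moment

Given $d$, set $\varepsilon_p=\chi_d(p)$ for $p\nmid d$, and use independent random signs for $p\mid d$. From now on $\mathbb E_D$ also averages over these signs, so $\varepsilon_\ell$ averages to $\chi_d(\ell)$. Write $\|\cdot\|_{D,s}$ for the associated norms. The same construction shows that a polynomial $C\ge0$ satisfies $\sum\hat C(\ell)(\frac m\ell)\ge0$ for every integer $m$. Note also that $|\hat C(\ell)|\le\mathbb EC$.

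Fix a smooth $W\ge1_{[1,2]}$ with compact support in $(0,\infty)$. For odd $n$, Poisson summation gives
$$\frac1D\sum_{m\in\mathbb Z}W\Big(\frac{|m|}D\Big)\Big(\frac mn\Big)=\sum_{k\in\mathbb Z}\frac{G_k(n)}n\widehat W\Big(\frac{kD}n\Big),\tag{4.1}$$
where $\widehat W(v)=2\int_0^\infty W(\xi)\cos(2\pi v\xi)\,d\xi$. The normalized Gauss sum $G_k(n)$ is multiplicative in $n$ [S, Lemma 2.3]. If $p^\alpha\|k$, with $\alpha=\infty$ for $k=0$, then
$$G_k(p^j)=\begin{cases}\phi(p^j)&j\le\alpha,\ j\text{ even},\\-p^\alpha&j=\alpha+1\text{ even},\\ \big(\frac{k/p^\alpha}p\big)p^{\alpha+1/2}&j=\alpha+1\text{ odd},\\0&\text{otherwise.}\end{cases}$$
For squarefree $1<n\le D^{1-\delta}$, the right side of (4.1) is $O(D^{-2})$. Positivity therefore gives
$$\mathbb E_DC\ll\mathbb EC\qquad\text{for every polynomial }C\ge0\text{ of length at most }D^{1-\delta}.\tag{4.2}$$

Put $U=D^{1/10000}$. Call $h$ *admissible* if it is holomorphic on $-\frac1{10}\le\Re z\le3$, is real on the real axis, vanishes at $\frac12$, and satisfies
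$$h(z)\ll U^{100}(1+D^{\Re z/2})(1+|z|)^{-20}.$$
Fix $\kappa\in\{0,1\}$, write $L(s,m)=\sum_{n\text{ odd}}(\frac mn)n^{-s}$, and define the real number
$$J_h(m)=\frac1{2\pi i}\int_{(3)}L(\tfrac12+z,m)\,(|m|/D)^{\kappa z}h(z)\,dz.$$
Also put $\zeta_P(s)=\zeta(s)\prod_{p\le P}(1-p^{-s})$ and $\Delta(z)=1+1/(|z|\log P)$.

**Proposition 7.** *Let $h$ be admissible, $3\le P\le Q$, and $0<\sigma\le\tau=1/(10\log P)$. Let $C\ge0$ be a polynomial in the primes up to $P$, of length at most $U$. Then*
$$\mathbb E_D[CJ_h(d)^2]\ll\mathbb E\big[C\,(V_1+V_2+D^{-1/10})\big],$$
*where*
$$V_1=\frac1{\log P}\int_{(\sigma)}\big(|F_P(z)|^2+|F_P(-z)|^2\big)|h(z)|^2\Delta(z)^2(1+|z|)^{1/100}\Big(1+\frac{P|z|^2}{Q^2}\Big)|dz|,$$
$$V_2=Q^{2\tau}\Big(\frac{|h(0)F_P(0)|}{\log P}+\int_{(-\tau)}|h(z)F_P(z)\zeta_P(1+2z)|\,|dz|\Big)^2.$$

*Proof.* On $\Re z=\sigma$, (2.1) and the usual bound for $\zeta(1+2z)$ give, up to factors $\log^{O(1)}(10+|z|)$,
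$$\prod_{p\le P}(1-p^{-1\pm2z})\ll\min(1,|z|)\Delta(z),\qquad\zeta_P(1+2z)\ll\Delta(z).\tag{4.3}$$
By positivity, extend the average to all integers $m$, with weight $W(|m|/D)/D$. Expand $CJ_h^2$ and apply (4.1), with $n=\ell n_1n_2$ and weight $W(\xi)\xi^{\kappa(z_1+z_2)}$.

**The frequency $k=0$.** Let $f$ be completely multiplicative with $f(p)=\eta_p\varepsilon_p$, where the independent variables $\eta_p\in\{0,1\}$ vanish with probability $1/p$. Then $G_0(n)/n=\mathbb Ef(n)$ and $\mathbb E[\varepsilon_\ell\mid f]=f(\ell)$. The contribution is thus $2\int W(\xi)\mathbb E[CJ_\xi^2]\,d\xi$, where $J_\xi$ is $J_h$ with $f$ replacing the character and $\xi$ replacing $|m|/D$.

Let $b$ run over squarefree integers with no prime factor up to $P$. Factoring the Euler product gives
$$J_\xi=\sum_b\frac{f(b)g(b)}{\sqrt b},\qquad g(b)=\frac1{2\pi i}\int_{(\sigma)}h(z)\xi^{\kappa z}F_P(z)\zeta_P(1+2z)\Theta(z)b^{-z}dz,$$
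where
$$\Theta(z)=\prod_{2<p\le P,\ \eta_p=0}(1-\varepsilon_pp^{-1/2-z})\prod_{p>P,\ \eta_p=0}(1-p^{-1-2z}).$$
For $\Re z\ge-\frac1{10}$ we have $|\Theta|\le\Theta_*=\prod_{\eta_p=0}(1+p^{-2/5})$. This majorant is independent of the signs, and $\mathbb E\Theta_*^2\ll1$. The average of $J_\xi^2$ over $(\varepsilon_p)_{p>P}$ is at most $\sum_bg(b)^2/b$.

For $b\le Q$, move the contour to $\Re z=-\tau$, crossing the pole at $0$. The upper bound sieve gives $\sum_{b\le Q}b^{2\tau-1}\ll Q^{2\tau}$. So these terms contribute $O(\Theta_*^2V_2)$.

For $b>Q$, split the range of $v=\log b$ into intervals $I$ of length $\beta=\sqrt P/Q$. On each interval the sieve gives $\sum1/b\ll\beta/\log P$, and
$$\sup_I|g(e^v)|^2\ll\beta^{-1}\int_I\big(|g(e^v)|^2+\beta^2|\partial_vg(e^v)|^2\big)dv.$$
Sum over $I$, insert $e^{2\sigma v}\ge1$, and apply Plancherel and (4.3). These terms contribute $O(\Theta_*^2V_1)$.

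**The frequencies $k\ne0$.** Let $\widetilde W$ be the Mellin transform of $W$, and $\gamma(u)=2(2\pi)^{-u}\Gamma(u)\cos(\pi u/2)$. By Mellin inversion, the coefficient of $\hat C(\ell)$ is
$$\sum_{k\ne0}\frac1{(2\pi i)^3}\iiint h(z_1)h(z_2)\gamma(u)\widetilde W(1-u+\kappa z_1+\kappa z_2)\Big(\frac\ell{|k|D}\Big)^uZ_k(z_1-u,z_2-u)\,dz_1dz_2du.$$
Here $\Re z_i=3$, $\Re u=2$, and
$$Z_k(v_1,v_2)=\sum_{n_1,n_2\text{ odd}}\frac{G_k(\ell n_1n_2)}{\ell n_1n_2}n_1^{-1/2-v_1}n_2^{-1/2-v_2}.$$
For $p\nmid2k\ell$, the Euler factor is $1+(\frac kp)(p^{-1-v_1}+p^{-1-v_2})$. When $\Re v_i\ge-\frac14$, the other factors are bounded by $(1-p^{-1/4})^{-2}$. In that region $Z_k$ is therefore $L(1+v_1,k)L(1+v_2,k)$ times a holomorphic function of size $(|k|\ell)^{o(1)}$. Away from its possible pole, $L(1+v,k)\ll(|k|(1+|v|))^{1/3}$.

Move $z_1,z_2$ to real part $7/4$. Poles occur only at $z_i=u$, and only if $k$ is a square. Every term other than the double residue is $O(D^{-1/8}U^{200}\ell^3)$, after summing over $k$. Summing over $\ell$ gives $O(D^{-1/10}\mathbb EC)$.

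**The double residue.** The table of Gauss sums gives
$$(1-p^{-2u})\sum_{i\ge0}\frac{G_{p^{2i}}(p^j)}{p^{j+2iu}}=p^{-ju}\Big(\frac{1_{j=0}}p+\mathbb E\big[\varepsilon_p^j(1+\varepsilon_pp^{u-1/2})(1-\varepsilon_pp^{-u-1/2})\big]\Big).$$
Indeed, the expectation is $1-1/p$ for even $j$ and $(p^u-p^{-u})/\sqrt p$ for odd $j$.

Take $j=v_p(\ell)+n$, multiply by $(n+1)p^{-n/2}$, and sum over $n\ge0$. The double residues, summed over square $k$ and over $\ell$, are then
$$\frac1{8\pi i}\int_{(2)}h(u)^2\gamma(u)\widetilde W(1-u+2\kappa u)D^{-u}\zeta(2u)\ \mathbb E\Big[C\prod_{2<p\le P}r_p\Big]\prod_{p>P}\mathbb Er_p\ du,$$
where
$$r_p=\Big(1-\frac1p\Big)^2\Big(\frac1p+\frac{1+\varepsilon_pp^{u-1/2}}{1-\varepsilon_pp^{-u-1/2}}\Big).$$
For $\Re u>0$ we have $\mathbb Er_p=(1-p^{-1-2u})^{-1}(1+O(p^{-2}))$. Since $h(\frac12)=0$, we may move to $\Re u=\sigma$. On that line, for $p\le P$,
$$r_p=\frac{(1-1/p)(1-p^{2u-1})(1+O(p^{-3/2}))}{(1-\varepsilon_pp^{-1/2-u})(1-\varepsilon_pp^{-1/2+u})}.$$
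Also $\gamma(u)\zeta(2u)\widetilde W(1\pm u)\ll|u|^{-1}(1+|u|)^{-2}$. By (4.3), the integral is
$$\ll\frac1{\log P}\int_{(\sigma)}|h(u)|^2\Delta(u)^2\,\mathbb E\big[C|F_P(u)F_P(-u)|\big]\,|du|\ll\mathbb E[CV_1].\qquad∎$$

## 5. Proof of Theorem 1

### 5.1 Smoothing

We use two estimates of Heath-Brown [HB]. For coefficients supported on $n\ll D$, and any $\epsilon>0$,
$$\mathbb E_D\Big|\sum a_n\chi_d(n)\Big|^2\ll_\epsilon D^\epsilon\sum_{mn=\square}|a_ma_n|,\qquad\|L(\tfrac12+it,\chi_d)\|_{D,4}\ll_\epsilon D^\epsilon(1+|t|)^{1/4+\epsilon}.\tag{5.1}$$

We may assume that $x$ is half an odd integer. Let $\psi_0$ be a smooth even probability density supported on $[-1,1]$. Put $\psi(z)=\int\psi_0(v)e^{zv}dv$ and $U'=\min(U,10x)$.

Replace $S_d(x)$ by $\int\psi_0(v)S_d(xe^{v/U'})\,dv$. If $U'=10x$, nothing changes. Otherwise the difference has bounded coefficients on an interval of length $O(x/U)$. By (5.1) and the divisor bound, its mean square is $O(D^\epsilon x/U)$.

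Write the smoothed sum as a Mellin integral on the critical line. If $x\le\sqrt D$, put $\kappa=0$ and
$$h_*(z)=\frac{\psi((\frac12+z)/U')}{\frac12+z}.$$
If $x>\sqrt D$, apply the functional equation, and put $\kappa=1$ and
$$h_*(z)=\frac{\psi((\frac12-z)/U')}{\frac12-z}\,\pi^{-z}\frac{\Gamma((\frac12+\mathfrak a+z)/2)}{\Gamma((\frac12+\mathfrak a-z)/2)},\qquad\mathfrak a=1_{d<0}.$$
In both cases set
$$h_0(z)=y^zh_*(z)\,(1-\chi_d(2)2^{-1/2-z})^{-1}(1-U^{z-1/2})^2.$$
The last factor makes $h_0$ admissible, and equals $1+O(U^{-1/2})$ on $\Re z=0$. Hence (5.1) gives $\|S_d(x)/\sqrt x-J_{h_0}\|_{D,2}\ll U^{-1/5}$.

There are at most six choices of $h_0$, according to the sign of $d$ and $\chi_d(2)$. We apply Proposition 7 to each and add the results. For $|\Re z|\le\frac1{10}$, Stirling's formula gives
$$h_0(z)\ll_jy^{\Re z}(1+|z|)^{\kappa\Re z-1}(1+|z|/U')^{-j}.$$

From now on put
$$\sigma=e^{-T}/100,\qquad\Omega_0=\exp(e^{T/2}),\qquad h_1(z)=h_0(z)\psi(z/\Omega_0),\qquad J=J_{h_1}.$$
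Decompose $h_0-h_1$ into pieces $h_0(z)\big(\psi(z/(2\Omega))-\psi(z/\Omega)\big)$ with $\Omega=2^i\Omega_0$. Stop with the piece $h_0(z)(1-\psi(z/\Omega))$ at the first $\Omega\ge U'$. Each piece vanishes at $0$, has $\Omega\ll y\Omega^\kappa$, and is
$$\ll y^{\Re z}(1+|z|)^{\kappa\Re z-1}\min(|z|/\Omega,\Omega/|z|)^2.$$

Apply Proposition 7 with $C=1$, $P=3$ and $Q=3\Omega^{2/3}$. Then $V_1\ll\Omega^{-1/4}$. Since $\zeta$ has bounded mean square on the line $1-2\tau$, we also have $V_2\ll\Omega^{4\tau/3}(y\Omega^\kappa)^{-2\tau}\ll\Omega^{-2\tau/3}$. Summing the pieces gives
$$\|S_d(x)/\sqrt x-J\|_{D,2}\ll\exp(-ce^{T/2}).\tag{5.2}$$

If $y$ is bounded, Proposition 7 with $P=Q=3$ gives $\mathbb E_DJ^2\ll1$, which proves the theorem. We assume from now on that $y$ is large.

### 5.2 The conditional variance

Let $2T/3\le N\le T-\frac32\log T$ and $P=\exp(e^N)$. Let $\phi(z)$ be one of
$$1,\qquad1-\psi(e^Nz),\qquad\psi(e^Nz)-\psi(e^{N+1}z),\qquad\psi(e^Nz).$$
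Then $h_1\phi$ is admissible. Define
$$\mathcal V_\phi=e^{-N}\int_{(\sigma)}\big(|F_P(z)|^2+|F_P(-z)|^2\big)\frac{|\phi(z)|^2\Delta(z)^2}{(1+|z|)^{3/2}}|dz|+e^{-2N}F_P(0)^2.$$
For $|\Re z|\le\tau$, independence gives $\|F_P(z)\|_4\le e^{O(T)}$. Thus $\|\mathcal V_\phi\|_2\le e^{O(T)}$.

Use Proposition 7 with $Q=P\ge\Omega_0^2$. The integral in $V_2$ has $L^4$ norm at most $y^{-\tau}e^{O(T)}\ll e^{-cT^{3/2}}$. So for every real polynomial $A$ in the primes up to $P$, of length at most $\sqrt U$,
$$\mathbb E_D[A^2J_{h_1\phi}^2]\ll\mathbb E[A^2\mathcal V_\phi]+e^{-T^{5/4}}\|A\|_4^2.\tag{5.3}$$
In particular, $\mathbb E_DJ_{h_1\phi}^2\le e^{C_1T}$ for a constant $C_1$.

### 5.3 The tail and the low moments

Take $N=\lfloor T-C_0\log T\rfloor$, with $C_0$ a large constant. For $\Lambda\ge e^{-T}$, put $a=(1+\mathcal V_\phi/\Lambda^2)^{-1}$. Lemma 5 gives a polynomial $A$ with
$$\|A-a\|_{16}\le e^{-T^2},\qquad\operatorname{length}(A)\le P^{T^{O(1)}}\le y^{1/T}.\tag{5.4}$$
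For all real $A$ and $X$,
$$1_{|X|>\Lambda}\le4A^2X^2/\Lambda^2+4(1-A)^2.$$
By (5.3) and (4.2), it therefore suffices that $A$ approximates $a$ in the random model. We obtain
$$\mathbb P_D(|J_{h_1\phi}|>\Lambda)\ll\mathbb E\min(1,\mathcal V_\phi/\Lambda^2)+e^{-T^{6/5}}.\tag{5.5}$$
Integrate this over $e^{-T}\le\Lambda\le e^{(C_1+1)T}$, and use the second moment for larger $\Lambda$. For fixed $0<\alpha\le\frac12$ this gives
$$\mathbb E_D|J_{h_1\phi}|^{2\alpha}\ll\mathbb E\mathcal V_\phi^\alpha+e^{-2\alpha T}.\tag{5.6}$$

Take $\phi=1$. Then $\mathcal V_1$ is bounded by a constant times a sum of $O(1)$ variables of the types $K$ and $K'$ in Proposition 3, with $|\nu|\ll T^{C_0}$. Hence $\mathbb E\mathcal V_1^q\ll T^{-q/2}$ and
$$\mathbb E\min(1,\mathcal V_1\sqrt T/\lambda^2)\ll1/\lambda\qquad(0<\lambda\le e^{(1/2-\delta/2)T}).\tag{5.7}$$
Together with (5.2), (5.5) and (5.6), this proves the first two bounds of Theorem 1.

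### 5.4 The first moment

Keep this $N$, put $R=\lfloor T-\frac32\log T\rfloor$, and write
$$1=\big(1-\psi(e^Nz)\big)+\sum_{N\le r<R}\big(\psi(e^rz)-\psi(e^{r+1}z)\big)+\psi(e^Rz).$$
The first piece has $|\phi|\Delta\ll1$. By (5.6) and Proposition 3, it contributes $O(T^{3/4})$ to $\mathbb E_D|J|$.

For the piece $\phi$ with index $r\le R$, use (5.3) with $r$ in place of $N$. Following Radziwiłł and Soundararajan, we use truncated exponentials $e_n(v)=\sum_{j\le n}v^j/j!$, with $n=2\lceil T^{5/4}\rceil$. They satisfy
$$|e_n(v)-e^v|\le e^{-n+e|v|},\qquad e_n(v)e_n(-v)\ge1.$$
The second inequality holds because the derivative of the product is $v^n(e_n(v)-e_n(-v))/n!$, which has the sign of $v$.

Put $X=\sum_{2<p\le P}\varepsilon_p/\sqrt p$, where now $P=\exp(e^r)$. The polynomials $e_n(\pm X/2)$ have length $y^{o(1)}$. Cauchy–Schwarz, (5.3) and (4.2) give
$$(\mathbb E_D|J_{h_1\phi}|)^2\le\mathbb E_D[e_n(X/2)^2]\ \mathbb E_D[e_n(-X/2)^2J_{h_1\phi}^2]\ll e^{r/2}\mathbb E[e^{-X}\mathcal V_\phi]+1.$$
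For $|\Re z|\le\sigma$, independence gives
$$\mathbb E[e^{-X}|F_P(z)|^2]\ll\exp\Big(r+\sum_{p\le P}\frac{(2\Re p^{-z}-1)^2}{2p}\Big)\ll e^{3r/2}(1+e^r|z|)^{O(1)}.$$
By the rapid decay of $\psi$, the squared mean is $O(1)$ for each of the $O(\log T)$ pieces with $r<R$. For the last piece it is $O(e^{-R}/\sigma)=O(T^{3/2})$. Thus $\mathbb E_D|J|\ll T^{3/4}$. ∎

## 6. Proof of Theorem 2

Here $y=x$. Take $N$, $P$ and $\mathcal V=\mathcal V_1$ as in §5.3. Let $1\le\lambda\le Te^{(1/2-\delta)T}$, and put
$$\Lambda=\lambda T^{-1/4},\qquad v=\mathcal V/\Lambda^2,\qquad w=v/(1+v)^2.$$
Let $Y=\lfloor x^\theta\rfloor$, where $\theta\in(0,\frac1{10})$ is chosen in Step 3. Constants in Steps 1 and 2 are independent of $\theta$, provided that $x$ is large in terms of $\theta$.

We build a short polynomial that correlates with $S_d(x)$ and apply Hölder's inequality, in the manner of Rudnick–Soundararajan and Harper. The use of one large prime and of Rankin's trick follows [H1].

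**Step 1: the variance is often large.** Now let $f$ be completely multiplicative with $f(p)=\eta_p\varepsilon_p$ and $\mathbb P(\eta_p=0)=1/(p+1)$, including $p=2$. Put
$$\bar f(n)=\mathbb E[f(n)\mid(\varepsilon_p)_{p>2}],\qquad s(u)=\sum_{\substack{n\le u\\ n\ Y\text{-smooth}}}\bar f(n),\qquad\mathcal M=\frac1{\log Y}\int_1^Y\frac{s(u)^2}{u^2}du.$$
The Euler factor of $\bar f$ at odd $p$ is $(1-\frac{t}{p+1})/(1-t)$ with $t=\varepsilon_pp^{-1/2-z}$. At $2$ it is $(1-t/3)/(1-t)$ with $t=2^{-1-2z}$. Plancherel therefore gives, for $0<\alpha\le\frac1{10}$,
$$I(\alpha):=\int_1^\infty\frac{s(u)^2}{u^{2+2\alpha}}du\asymp\int_{\mathbb R}\frac{|F_Y(\alpha+it)|^2}{1+t^2}dt.$$

Take $\alpha=H/\log Y$, with $H\ge2$ constant. By Proposition 3, with probability $\gg1/\lambda$ we have both $\alpha I(\alpha)\ge c_2\Lambda^2$ and $\alpha I(\alpha/2)\le C_2\Lambda^2$, where $c_2,C_2$ are independent of $H$. Since $\mathcal M\log Y\ge I(\alpha)-e^{-H}I(\alpha/2)$, a large choice of $H$ gives
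$$\mathbb P(\mathcal M>c\Lambda^2)\gg1/\lambda.\tag{6.1}$$

In the other direction, $\mathcal M\ll I(\sigma)/\log Y$. On $\Re z=\sigma$, (2.1) gives
$$\mathbb E\Big|\frac{F_Y(z)}{F_P(z)}\Big|^2=\prod_{P<p\le Y}\frac{1+p^{-1-2\sigma}}{|1-p^{-1-2z}|^2}\ll\frac{\log Y}{\log P}\Delta(z)^2\log^{O(1)}(10+|z|).$$
Hence $\mathbb E[\mathcal M\mid(\varepsilon_p)_{p\le P}]\ll\mathcal V$.

Let $b>0$ be a small constant. By this bound and (5.7), the events $\{v>b^{-2}\}$ and $\{v<b^2,\ \mathcal M>c\Lambda^2\}$ both have probability $O(b/\lambda)$. So (6.1) remains true under the extra condition $b^2\le v\le b^{-2}$. Since $w$ and $vw$ are at most $\min(1,v)$, we conclude that
$$\mathbb E[w^3\sqrt{\mathcal M}]\gg\frac\Lambda\lambda,\qquad\mathbb Ew\ll\frac1\lambda,\qquad\mathbb E[w\mathcal M]\ll\mathbb E[w\mathcal V]\ll\frac{\Lambda^2}\lambda.\tag{6.2}$$

**Step 2: the test polynomial.** Let $\varpi$ run over the primes in $(x/Y,x]$, and define the vector $\mathbf s=(\theta x)^{-1/2}(s(x/\varpi))_\varpi$. By the prime number theorem in short intervals, for each integer $1\le j<Y$ there are $\asymp x/(j^2\log x)$ primes with $\lfloor x/\varpi\rfloor=j$. Hence $|\mathbf s|^2\asymp\mathcal M>0$. The same equivalence of norms holds for any function that is constant on the intervals $[j,j+1)$.

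Changing the sign $\varepsilon_p$ changes $s(u)$ by $\sum_{j\ge1}c_js(u/p^j)$, with bounded $c_j$. Dilation by $p^j$ has norm at most $p^{-j/2}$ on $L^2([1,Y],du/u^2)$. So $\mathbf s$ changes by $O(|\mathbf s|/\sqrt p)$. Also $w$ changes by a factor $e^{O(1/\sqrt p)}$. Thus $\mathbf g=w\,\mathbf s/|\mathbf s|$ satisfies
$$\|\mathbf g\|_4\ll\lambda^{-1/4},\qquad\|\partial_p\mathbf g\|_4\ll\lambda^{-1/4}p^{-1/2}.$$

Lemma 6 gives a polynomial $\mathbf B=(B_\varpi)_\varpi$ of length $Y^{O_\beta(1)}$ with $\|\mathbf g-\mathbf B\|_4\le\beta\lambda^{-1/4}$. For a small constant $\beta$, (6.2) yields
$$\mathbb E[w^2\langle\mathbf s,\mathbf B\rangle]\ge\mathbb E[w^3|\mathbf s|]-\beta\lambda^{-1/4}\|w\mathbf s\|_2\|w\|_4\gg\Lambda/\lambda.$$

Since $w=a(1-a)$, (5.4) gives a polynomial $A$ in the primes up to $P$, of length at most $x^{2/T}$, with $\|A-w\|_8\ll e^{-T^2}$. Put $B=\sum_\varpi(1+1/\varpi)\varepsilon_\varpi B_\varpi$. Khintchine's inequality gives $\mathbb EB^4\ll1/\lambda$. As every $\varpi$ exceeds $\sqrt x$,
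$$\mathbb E\Big[A^2B\sum_{n\le x}f(n)\Big]=\sqrt{\theta x}\ \mathbb E[A^2\langle\mathbf s,\mathbf B\rangle]\gg\sqrt{\theta x}\,\frac\Lambda\lambda.\tag{6.3}$$

**Step 3: transfer to characters.** Fix $\theta$ so small that $B$ and $A^2B$ have length at most $x^{1+\delta}$. We use the classical orthogonality relation (see [GS, §4])
$$\mathbb E_D\chi_d(n)=\mathbb Ef(n)+O_\epsilon(D^{-1/2}n^{1/4+\epsilon}).$$
By Parseval, the coefficients of $A^2B$ have absolute sum $O(x^{(1+\delta)/2})$. Replacing $f$ by $\chi_d$ in (6.3) therefore causes an error $O(D^{-1/2}x^{2+\delta})=O(x^\delta)$, which is negligible.

By (4.2), (5.3) and (6.2),
$$\|B\|_{D,4}\ll\lambda^{-1/4},\qquad\|A\|_{D,j}\ll\lambda^{-1/j}\quad(j=2,4,8),\qquad\|AJ\|_{D,2}\ll\Lambda\lambda^{-1/2}.$$
The first of these uses $x\le D^{1/4-\delta}$. By (5.2) and Hölder's inequality, we may replace $S_d(x)/\sqrt x$ by $J$ in the correlation. For any $c>0$, Hölder's inequality then gives
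$$\frac\Lambda\lambda\ll\mathbb E_D|JA^2B|\le c\Lambda\|A\|_{D,2}\|A\|_{D,4}\|B\|_{D,4}+\mathbb P_D(|J|>c\Lambda)^{1/8}\|AJ\|_{D,2}\|A\|_{D,8}\|B\|_{D,4}.$$
The first term on the right is $O(c\Lambda/\lambda)$, and the three norms in the second have product $O(\Lambda\lambda^{-7/8})$. Taking $c$ small, we obtain $\mathbb P_D(|J|>c\Lambda)\gg1/\lambda$.

Rescaling $\lambda$ by a constant and using (5.2) proves the lower bound for the tail. The case $\lambda=1$ gives the lower bound for the $2q$-th moment. Finally,
$$\mathbb E_D|S_d(x)|\gg\frac{\sqrt x}{T^{1/4}}\int_1^{e^{T/4}}\frac{d\lambda}\lambda\gg\sqrt x\,T^{3/4}.\qquad∎$$
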